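# Random lattices attain Rogers' covering bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every convex body $K\subset\mathbb R^n$, a Haar-random lattice gives with high probability a covering of density at most $n\log n+O(n\log\log n)$. For the ball and the cross-polytope the leading term is $\frac12n\log n$. Thus typical lattices match, to leading order, the non-lattice bounds of Rogers and Dumer. The previous bound for random lattices was $O(n^2)$. As an application we locate the Marklof–Strömbergsson limit laws for diameters of random circulant graphs of large degree.

## 1. Introduction

Let $\mu_n$ be the $\mathrm{SL}_n(\mathbb R)$-invariant probability measure on lattices of covolume one. For a convex body $K$, let $\rho(K,L)=\min\{r: L+rK=\mathbb R^n\}$ and $\Theta(K,L)=\rho(K,L)^n\operatorname{vol}K$. The lattice covering density of $K$ is $\theta_L(K)=\inf_L\Theta(K,L)$.

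### Previous results

*Arbitrary translates.* Rogers [R1] showed that translates of any $K$ cover space with density at most $n\log n+n\log\log n+5n$. For the ball, Dumer [D] obtained $(\frac12+o(1))n\log n$. The construction with independent random centres cannot beat the constant $\frac12$ for any body [BGLPS].

*The best lattice.* Rogers [R3] proved $\theta_L(K)\le n^{\log_2\log n+O(1)}$, and Ordentlich, Regev and Weiss [ORW1] proved $\theta_L(K)=O(n^2)$. Li and Liu [LL] proved $\theta_L(K)\le n\log n\,(\log\log n)^{10/3+o(1)}$, which was new even for the ball, and they report an improvement of the exponent to $2.729\ldots$. They also construct bodies with $\theta_L(K)\ge cn\log n$. I recall, but cannot confirm, a later announcement of the existence bound $O(n\log n)$ with an unspecified constant.

*A typical lattice.* Marklof and Strömbergsson [MS] showed that rescaled diameters of random circulant graphs converge in law to $\rho(K,L)$, with $K$ a simplex or a cross-polytope. Strömbergsson [St] proved that typically $\Theta(K,L)\le1.757^n$. Ordentlich, Regev and Weiss [ORW1] reduced this to $O(n^2)$. They asked whether the exponent $2$ can be improved, even for the ball.

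### New results

Let $\Pi^*K=\{v:|v|\operatorname{vol}_{n-1}(K|v^\perp)\le1\}$ be the polar projection body, and put
$$\mathfrak h(K)=-\log\big((\operatorname{vol}K)^{n-1}\operatorname{vol}\Pi^*K\big).$$
This is an affine invariant. The projection inequalities of Petty and Zhang [Sch, Ch. 10] give
$$\tfrac12n\log n-O(n)=\mathfrak h(\text{ball})\le\mathfrak h(K)\le n\log n .$$

**Theorem.** *There are an absolute constant $C_0$ and a sequence $\varepsilon_n\to0$ such that, for every convex body $K\subset\mathbb R^n$, with $\mu_n$-probability at least $1-\varepsilon_n$,*
$$n/30\le\Theta(K,L)\le\mathfrak h(K)+C_0\,n\log\log n .$$

So the typical covering density is $n^{1+o(1)}$ for every body, which answers the question of [ORW1].

**Corollary 1.** *Every convex body satisfies $\theta_L(K)\le n\log n+O(n\log\log n)$. The ball and the cross-polytope satisfy $\theta_L(K)\le\frac12n\log n+O(n\log\log n)$.*

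*Proof.* For the unit $\ell_1$-ball, Cauchy's formula gives $|v|\operatorname{vol}_{n-1}(K|v^\perp)/\operatorname{vol}K=\frac n2\mathbb E|\sum\pm v_i|\le\frac n2|v|$. Since $\operatorname{vol}K=2^n/n!$, we get $\mathfrak h(K)\le\frac12n\log n+O(n)$. ∎

By [LL], the order $n\log n$ is optimal for general $K$.

In [MS], the diameter of a random circulant digraph with $N$ vertices and $k$ generators, divided by $N^{1/k}$, converges in law to $R_k^+=(k!\,\Theta(\text{simplex},L))^{1/k}$. In the undirected case the limit is $R_k=\frac12(k!\,\Theta(\text{cross-polytope},L))^{1/k}$. Stirling's formula gives the following.

**Corollary 2.** *With probability tending to one as $k\to\infty$, both $R_k^+$ and $2R_k$ equal*
$$\frac ke+\frac{3\log k}{2e}+O(\log\log k).$$

I expect that typically $\Theta(K,L)\sim\mathfrak h(K)$, by analogy with Poisson coverings [J]. That lower bound is not proved here.

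### Method

If $\operatorname{vol}K=V$, a Poisson process misses $K$ with probability $e^{-V}$. Rogers [R2] proved the same for a random translated lattice when $V\le cn$. We need $V\asymp n\log n$, where the lattice points in $K$ are linearly dependent.

We smooth $1_K$ by the heat flow of a group of shears. Since $\mu_n$ is invariant, a softened hole probability changes along the flow only through a sum over pairs of distinct points. We bound this sum by sampling fewer than $n$ of the points, so that Siegel's formula applies. The bound can fail when points crowd near a small part of the boundary. We deal with this by running the flow on a weighted tree of eroded bodies. The final step for the smoothed function combines Rogers' squaring argument [R3] with the Hecke correspondence, as used in [ORW1].

## 2. Tools

Throughout, $n$ is large, $c,C$ are positive absolute constants, and all estimates are uniform in $K$. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm.

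A *grid* is a set $\Gamma=x+L$. A random grid has $L\sim\mu_n$ and $x$ uniform modulo $L$. A tuple in $\Gamma$ is *free* if it is affinely independent. Its *index* is the index of the group generated by its differences in the intersection of $L$ with their span.

**(T1)** For $r\le n/4$, $Q\ge1$ and measurable $g\ge0$,
$$\mathbb E\sum_{(y_1,\dots,y_r)\text{ free, of index}\ge Q}g(y_1,\dots,y_r)\le2Q^{-n/2}\int g .$$
Indeed, $\mathbb Z^{r-1}$ has at most $q^{r-1}$ subgroups of index $q$. By Siegel's formula for primitive tuples [Si], each contributes at most $q^{-n}\int g$.

**(T2)** (Rogers [R2]; see [ORW1, Thm. 2.3].) A random grid misses a Borel set of volume $v\le n/8$ with probability $e^{-v}+O(e^{-n/8})$.

Consequently, if $0\le q\le1$ and $\int q\le n/10$, then $\mathbb E\prod_{y\in\Gamma}(1-q(y))\le Ce^{-\int q}$. To see this, give the cubes of a fine partition independent uniform marks in $[0,1]$, apply (T2) to the set where the mark is below $q$, and let the mesh tend to zero.

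**(T3)** [ORW2, Thm. 1.1] If $M$ is a convex body with $\operatorname{vol}M\ge2^{73}\delta^{-6.5}n^3$, then with probability at least $1-\delta$ every translate of $M$ contains between $\frac12\operatorname{vol}M$ and $\frac32\operatorname{vol}M$ points of $L$. By dilation, the upper bound $2\operatorname{vol}M+C(n/\delta)^7$ holds with this probability for any convex body $M$.

**(T4)** [ORW1, Prop. 2.1] Let $p$ be prime and $L_0$ a Haar-random lattice of covolume $p^r$. A uniformly random $L\supset L_0$ with $L/L_0\cong\mathbb F_p^r$ has law $\mu_n$.

**(T5)** If $X$ is isotropic and log-concave in dimension at most $n$, then $\operatorname{Var}|X|\le C\log n$ [K]. With the Eldan–Lehec comparison theorem [EL], this gives, for unit vectors $u_i$,
$$\mathbb E\max_{i\le N}|\langle X,u_i\rangle|\le C\log^2n\,\sqrt{\log 2N}.$$

**(T6)** [LPSX] An integer matrix with $r$ rows, rank $r$, and all $r\times r$ minors at most $\Delta$ in absolute value has at most $r^2\Delta^2$ nonzero columns that are distinct up to sign.

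**(T7)** [HW] For a probability measure and a class of sets of VC dimension $v$, there is a set of at most $C(v/\varepsilon)\log(2v/\varepsilon)$ points meeting every member of measure at least $\varepsilon$.

**Convexity.** Let $V=\operatorname{vol}K$ and let $\sigma_K$ be the surface area measure. For compact convex $M\ni0$ with support function $h_M$, put $\kappa(M)=V^{-1}\int h_M\,d\sigma_K$. The norm
$$\|v\|=\kappa([0,v])=\frac1{2V}\int|\langle u,v\rangle|\,d\sigma_K(u)$$
has unit ball $D=V\,\Pi^*K$, so $\operatorname{vol}D=Ve^{-\mathfrak h(K)}$. Write $K'\ominus M=\{y:y+M\subset K'\}$. Then
$$\operatorname{vol}(K+M)\le Ve^{\kappa(M)},\qquad\operatorname{vol}(K\cap(K+v))\le Ve^{-\|v\|},\tag{1}$$
$$\operatorname{vol}(K'\ominus M)\ge\operatorname{vol}K'-V\kappa(M)\quad\text{for convex }K'\subset K.\tag{2}$$
The bounds (1) are tangent-line bounds for log-concave functions. The bound (2) follows from the volume formula for inner parallel bodies and monotonicity of mixed volumes [Sch, §7.5]. Also $D\subset K-K\subset(n+1)(K-b)$, where $b$ is the centroid.

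**Proof of the lower bound.** Take $V=n/30$, and let $\epsilon(L)$ be the fraction of space not covered by $L+K$. By (T2), $\mathbb E\epsilon=e^{-V}+O(e^{-n/8})$. Apply (T2) to $K\cup(K+v)$ and average $v$ over a ball whose radius tends to infinity. This gives $\mathbb E\epsilon^2=e^{-2V}+O(e^{-n/8})$. By Chebyshev's inequality, $\epsilon>0$ with probability $1-o(1)$. ∎

## 3. The flow

Scale $K$ so that $V=\mathfrak h(K)+C_0n\log\log n$. Until Section 7 we use only $\frac13n\log n\le V\le2n\log n$. We must show that $L+K=\mathbb R^n$ with probability $1-o(1)$. Put
$$\alpha=\log^3n,\quad T=\log^5n,\quad\lambda=\log^6n,\quad\Lambda=\lambda^{40},\quad d=\lceil\Lambda^{210}\rceil,\quad H=100\,n\log n .$$

Fix a $d$-dimensional subspace $E$. Choose a centred ellipsoid $B\subset E$ minimizing $\kappa(B)$ for its volume, and scale it so that $\kappa(B)=1$. After a linear map of determinant one, $B$ is the Euclidean unit ball of $E$. The first-order condition for the minimum is
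$$\int\frac{\langle u,e\rangle^2}{h_B(u)}\,d\sigma_K(u)=\frac{V|e|^2}d\qquad(e\in E).$$
Hence, with $\gamma$ a standard Gaussian in $E$,
$$\|e\|\le\frac{|e|}{2\sqrt d},\qquad\mathbb E\|\gamma\|=\frac1{\sqrt{2\pi}},\qquad\mathbb P(\|\gamma\|\le\tfrac15)\le e^{-cd}.\tag{3}$$

Define $\mathcal E$ by $h_{\mathcal E}(u)=\mathbb E|\langle v,u\rangle|$, with $v$ uniform in $D/\alpha$. Let $W=\mathcal E+B/\alpha$, so that $\kappa(W)\le3/\alpha$. Put $K^-=K\ominus(\log^2n)W$ and
$$\varphi=\int_0^\infty\alpha e^{-\alpha\rho}\,1_{K^-+\rho B}\,d\rho .$$
Thus $\varphi=e^{-\alpha\operatorname{dist}(\cdot,K^-)}$, with distance measured inside cosets of $E$. This function is log-concave. By (1) and (2), $V-6n\le\operatorname{vol}K^-\le\int\varphi\le2V$.

Translate $K$ so that $\varphi$ has barycentre $0$. Choose a linear map $z:\mathbb R^n\to\mathbb R^{n-d}$ with kernel $E$ such that $X=\sqrt n\,z$ is isotropic under the normalized density $\varphi$. We write $z$ for $z(y)$.

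**Lemma 1.** *There is a closed convex set $\mathcal Z\subset\{|z|\le2\}$ such that $f^\circ=\varphi1_{z\in\mathcal Z}$ satisfies $\int f^\circ\ge V-Cn$ and, for all matrices $\theta$ with $|\theta|\le1$,*
$$\int f^\circ\exp\big(cn|\theta z|^2/\log^8n\big)\le4V.$$

*Proof.* First remove $\{|z|>2\}$. For each $q=1,2,4,\ldots$ up to $4n$, repeatedly remove a set $\{|\langle X,u\rangle|>\sqrt q\log^4n\}$, with $|u|=1$, whose remaining probability is at least $e^{-q}$. This stops after at most $e^q$ steps. By (T5) and Markov's inequality it removes probability at most $C/\log^2n$. The total loss is therefore at most $C/\log n$.

On the remaining set, every $\langle X,u\rangle$ has subgaussian tails at scale $\log^4n$. This proves the claim for $\theta$ of rank one. The singular value decomposition and Jensen's inequality give the general case. ∎

Call $f$ *admissible* if it is log-concave, $0\le f\le f^\circ$, and $f(y+e)\le\exp(\alpha|e|)f(y)$ for all $e\in E$.

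For linear $\theta:\mathbb R^{n-d}\to E$ put $g_\theta y=y+\theta z$. These shears form an abelian subgroup of $\mathrm{SL}_n(\mathbb R)$, with derivatives $\partial_\theta f=\langle\nabla_Ef,\theta z\rangle$. For $t\in I=[1/n,T]$ and a standard Gaussian matrix $\vartheta$, define
$$f_t(y)=\mathbb Ef(g_{\sqrt t\vartheta}\,y)=\mathbb Ef(y+\sqrt t\,|z|\,\gamma).$$
Then $2\partial_tf_t=\sum_\theta\partial_\theta^2f_t$, summed over an orthonormal basis of matrices.

On each coset of $E$, the function $f_t$ is log-concave, satisfies $|\nabla_Ef_t|\le\alpha f_t$, and has the same integral as $f$. Differentiating the density of $\sqrt t\gamma$ shows that $f_t$ and $\nabla_Ef_t$ are $n^2$-Lipschitz in $t\in I$. Separating $y$ from $K$ inside its coset gives
$$f_t(y)\le\mathbb Ee^{-2(\rho+\sqrt t|z|\gamma_1)}\le e^{8T-2\rho}\qquad(y\notin K+\rho B).\tag{4}$$

Put
$$R=\{y:\max_{t\in I}f^\circ_t(y)\ge e^{-\lambda}\},\qquad U=K+\lambda B.$$
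Then $R\subset U$, $\operatorname{vol}U\le e^{2\lambda}$, and $1_R\le e^{3\lambda}\int_If_t^\circ\,dt$. Lemma 1 therefore gives, for $|\theta|\le1$ and $s\ge\lambda$,
$$\operatorname{vol}\{y\in R:n|\theta z|^2\ge\lambda^2s\}\le e^{-s}.\tag{5}$$

**Lemma 2.** *There is a space $\mathcal A$ of matrices, of codimension at most $\lambda^4nd^{-1/4}$, such that for all admissible $f$ and all $\theta\in\mathcal A$,*
$$\sqrt n\int|\partial_\theta f|\le2Vd^{-1/16}|\theta|.$$

*Proof.* For a unit vector $u\in E$, (1) and (3) give
$$\sqrt d\operatorname{vol}_{n-1}((K+\rho B)|u^\perp)\le\operatorname{vol}(K+\rho B+[0,\sqrt d\,u])\le Ve^{\rho+1/2}.$$
Hence $\int|\langle\nabla_Ef^\circ,u\rangle|\le CV/\sqrt d$.

Let $a=\nabla_E\log f^\circ$, so $|a|\le\alpha$, and let $\Sigma=\int f^\circ\,(a\otimes z)^{\otimes2}$. Then
$$\operatorname{tr}\Sigma^2=\iint f^\circ(y)f^\circ(y')\langle a,a'\rangle^2\langle z,z'\rangle^2\le\frac{\lambda^4V^2}{n\sqrt d}.$$
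Indeed, pairs with $\langle z,z'\rangle^2>\lambda^2/n$ contribute $o(1)$ by Lemma 1, and the others contribute at most $C\lambda^2\alpha^3V^2/(n\sqrt d)$.

Let $\mathcal A$ be spanned by the eigenvectors of $\Sigma$ with eigenvalue at most $Vd^{-1/8}/n$. The codimension bound follows, and Cauchy–Schwarz gives the claim for $f^\circ$. On a line, the total variation of an integrable log-concave function is twice its maximum. So $\int|\partial_\theta f|\le\int|\partial_\theta f^\circ|$. ∎

## 4. Properties of almost all grids

If $c_1,\dots,c_N$ span $\mathbb R^r$ and $b_j\in\mathbb R^n$, then
$$\int\prod_{j=1}^N1_U\Big(b_j+\sum_ic_{ji}y_i\Big)\,dy_1\cdots dy_r\le e^{3\lambda r}\left(\frac{(N/r)^r}{\det\sum_jc_jc_j^{\mathsf T}}\right)^{n/2}.\tag{6}$$
To prove this, use the rearrangement inequality [BLL] to replace each set by the centred ball of the same volume, of radius $\varrho$. Bound its indicator by $\exp(\frac{rn}{2N}(1-|y|^2/\varrho^2))$, integrate, and apply Stirling's formula.

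Let $c_0=2^{-12}$ and $\mathcal B^\pm=\{v:\operatorname{vol}(U\cap(v\mp U))\ge e^{-c_0n}\}$. These sets are convex, and each has volume less than $8^{-n}\operatorname{vol}U$. Otherwise Riesz's rearrangement inequality would bound the mean overlap, on a subset of exactly that volume, by
$$\big(2^{-n}+(1-2^{-10})^{n/2}\big)\operatorname{vol}U<e^{-c_0n}.$$
By the Rogers–Shephard inequality, $\operatorname{vol}(\mathcal B^+-\mathcal B^+)\le2^{-n}\operatorname{vol}U$.

Put $m=\lceil\log^2n\rceil$ and $m_1=10m^2$. Call $L$ *good* if the following hold.

* **(G1)** $L\setminus\{0\}$ misses $\mathcal B^-$, $\mathcal B^+-\mathcal B^+$ and $D$.
* **(G2)** For all integers $j\ge1$, every translate of $K+jB$ contains at most $(nj)^Ce^j$ points of $L$, and every translate of $K+jW$ contains at most $(nj)^Ce^{3j/\alpha}$.
* **(G3)** For every $x$, every free tuple of at most $m_1$ points of $(x+L)\cap U$ has index less than $100m_1^2$.

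A lattice is good with probability $1-O(n^{-10})$. For (G1) use Siegel's formula. For (G2) use (1) and (T3) with $\delta=n^{-10}j^{-2}$. For (G3), let $U'=U+(U-u_0)/m_1$ with $u_0\in U$. If (G3) fails, the number of such tuples of index at least $100m_1^2$ in $(x+L)\cap U'$ has mean at least $m_1^{-n}$ over $x$. By (T1), this has probability at most $m_1^n(10m_1)^{-n}e^{n+o(n)}$.

An *antipodal pair* is a pair of distinct points of $\Gamma\cap U$ with sum in $\mathcal B^+$. If $L$ is good, all such pairs have the same sum, so they form a matching. Call a subset of $\Gamma\cap U$ *simple* if it contains at most one antipodal pair. For good $L$, every subset splits into two simple sets.

The *nullity* of a set is its size minus the size of a maximal free subset. Put $k=\lfloor n/\lambda^2\rfloor$ and $\ell=\lceil\lambda^5\rceil$.

**Lemma 3.** *Outside an event of probability $3e^{-H}$, if $L$ is good, then every simple set $S$ with $\#S\le k$ has nullity at most $\ell$.*

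*Proof.* Identify $y$ with $(y,1)$, in the lattice generated by $\Gamma\times\{1\}$. Free then means linearly independent. Among the bases of one subspace, indices are proportional to absolute determinants. A *circuit* is a minimal dependent set. Deleting one point, we may assume that $S$ has no antipodal pair.

By (T1), outside probability $e^{-H}$, all free tuples of at most $k$ points of $\Gamma\cap U$ have index at most $Q=n^{201}$. Assume this. By Cramer's rule, a point of $\Gamma\cap U$ in the span of such an $r$-tuple has one of at most $(3Q^2)^r$ coefficient vectors.

*Long circuits.* Suppose a set of at most $k$ points of $\Gamma\cap U$ has nullity $m$ and no circuit of size at most $10m$. Deleting an element of a circuit $m$ times in succession shows that it has at least $(10m)^m/m!\ge10^m$ bases.

Express its points in a basis of least index. All nonzero maximal minors of the coefficient matrix then have absolute value at least $1$. By Cauchy–Binet, the determinant in (6) is at least $10^m$, while $(N/r)^r\le e^m$. There are $e^{o(nm)}$ coefficient matrices. By (T1) and (6), such a set exists with probability at most $e^{o(nm)}(e/10)^{nm/2}\le e^{-H}$.

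*Short circuits.* Start with the zero subspace. At each step choose, if possible, points $y_1,\dots,y_N\in S$ with $2\le N\le10m$ that form a circuit modulo the current subspace, and add them to it. Number them so that
$$y_N=b+\sum_{i<N}c_iy_i,\qquad|c_i|\ge1,$$
with $b$ in the old subspace. The points $y_1,\dots,y_{N-1}$ from all the steps together form a free tuple.

Suppose $m$ steps can be made. There are $e^{o(n)}$ possible coefficient patterns. Fix a pattern and the earlier points, and integrate over the new free points of one step.

* If $N\ge3$, then (6) gives $e^{o(n)}(3/4)^{n/2}$, since the determinant is $1+\sum c_i^2\ge N$.
* If $N=2$ and $c_1=\pm1$, then $b\notin\mathcal B^\mp$, by (G1) or by the absence of antipodal pairs. The integral is then at most $e^{-c_0n}$.
* If $N=2$ and $|c_1|>1$, use the bound $\operatorname{vol}U$.

There are at most $\log_2Q=o(m)$ steps of the third kind. Indeed, let $q\le Q$ be the index obtained by replacing $y_1$ by $y_2$ in all of them. Undoing any subset of these replacements divides $q$ by the product of the corresponding $|c_1|$, and the result is an integer. Arguing one prime at a time, the product of the reduced numerators of these $|c_1|$ divides $q$. Each numerator is at least $2$.

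Integrating from the last step to the first, (T1) shows that $m$ steps are possible with probability at most $e^{-c_0nm/2}\le e^{-H}$.

Outside the three events, the process stops at a subspace of dimension at most $m_1$. By (G3) and (T6), this subspace contains $O(m_1^6)=O(\lambda^4)$ points of $S$. The other points contain no circuit of size at most $10m$, so their nullity is less than $m$. ∎

**Lemma 4.** *Let $s\ge\lambda^3$. To each tuple $\mathbf y$ of at most $k/2$ points of $U$, possibly empty, assign measurably a set $Y(\mathbf y)\subset U$. Outside the event of Lemma 3 and a further event of probability $e^{-H}$, the following holds if $L$ is good. For every simple $S$ and every free $\mathbf y\subset S$ with $\operatorname{vol}Y(\mathbf y)\le e^{-s}$,*
$$\#\big((S\setminus\mathbf y)\cap Y(\mathbf y)\big)\le2H/s+\ell .$$

*Proof.* Let $j=\lceil2H/s\rceil$, so that $j+\ell\le k/2$. If the bound fails, Lemma 3 lets us extend $\mathbf y$ to a free tuple by $j$ points of $Y(\mathbf y)$. By (T1), this has probability at most $2ke^{2\lambda k}e^{-sj}\le e^{-H}$. ∎

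Call an event *negligible* if its probability is $O(e^{-H/2})$.

**Lemma 5.** *Outside a negligible event, the following holds if $L$ is good. For all weights $0\le w\le\lambda$ on $\Gamma\cap R$ with $\sum w\le\lambda n$, and all matrices $\theta$,*
$$\sum_yw(y)|\theta z|^2\le\lambda^8|\theta|^2 .$$

*Proof.* It suffices to show $\sum w\langle z,u\rangle^2\le C\lambda^6$ for the at most $9^n$ vectors $u$ in a $\frac14$-net of the sphere. Points with $n\langle z,u\rangle^2<\lambda^5$ contribute at most $\lambda^6$.

Let $s=2^i\lambda^3\le4n/\lambda^2$. By (5) and Lemma 4 with empty $\mathbf y$, at most $4H/s+2\ell$ points have $\lambda^2s\le n\langle z,u\rangle^2<2\lambda^2s$. Summed over $s$, their contribution is $O(\lambda^3\log^2n+\lambda\ell)$. ∎

Let $\mathcal B=\{v:\operatorname{vol}(U\cap(v-U))\ge e^{-\Lambda}\}$. Call the grid $x+L$ *symmetric* if $2x+L$ meets $\mathcal B$.

**Lemma 6.** *(a) Outside a negligible event, a nonsymmetric grid with good $L$ has at most $5H/\Lambda$ points in antipodal pairs.*

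*(b) There is an absolute constant $C_1$ such that, for every $L$, the $x\in\mathbb R^n/L$ giving symmetric grids have measure at most $(\log n)^{C_1n}\operatorname{vol}D$.*

*Proof.* (a) Apply Lemma 4 with $Y(y_1,y_2)=U\cap(y_1+y_2-U)$ and $s=\Lambda$. Take $S$ to consist of one antipodal pair and one point from each other pair.

(b) Doubling preserves Haar measure on the torus, so it suffices to bound $b=\operatorname{vol}\mathcal B$. Let $\mathcal V=\{v:\operatorname{vol}(U\cap(U+v))\ge e^{-3\Lambda}\}$. Cauchy–Schwarz, applied to $1_U$ and $y\mapsto\int_{\mathcal B}1_U(v-y)\,dv$, gives
$$e^{-2\Lambda}b^2\le\operatorname{vol}U\,\big(e^{-3\Lambda}b^2+b\operatorname{vol}\mathcal V\operatorname{vol}U\big).$$
Hence $b\le e^{3\Lambda}\operatorname{vol}\mathcal V$.

The ball $\lambda B$ is covered by $n^{3d}$ translates of $B/(n^2+n)$. Since $B\subset D$, it follows that $U$ is covered by $n^{3d}$ translates of $(1+1/n)K$. By (1), $\mathcal V$ is then covered by $n^{6d}$ translates of $(Cd\log n)D$. The claim follows because $d$ is bounded by a fixed power of $\log n$. ∎

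## 5. The main estimate

Put $\beta=1-1/\log n$. For admissible $f$ and $t\in I$, define
$$\phi=1-\beta f_t,\qquad w=|\nabla_E\log\phi|,\qquad\xi=\operatorname{Proj}_{\mathcal A}(\nabla_E\log\phi\otimes z),\qquad\zeta=\xi/w,$$
with $\zeta=0$ where $w=0$. Then $w\le(\log^4n)f_t$ and $|\zeta|\le2$. For $\theta\in\mathcal A$ we have $\langle\xi,\theta\rangle=\partial_\theta\log\phi$ and $|\langle\zeta,\theta\rangle|\le|\theta z|$. Both $w$ and $\xi$ are $n^3$-Lipschitz in $t$.

### A tree of eroded functions

Let $I'\subset I$ be an $e^{-3\lambda}$-net of size at most $e^{4\lambda}$. Subsets of $\mathcal A$ defined by at most $e^{3\lambda}$ inequalities of degree at most two form a class of VC dimension at most $e^{4\lambda}$. For each time in $I'$, apply (T7) to the law of $\zeta(y)$ with $y$ uniform in $R$. We obtain a set $\mathcal N(f)\subset\mathcal A$ of at most $e^{2\Lambda}$ vectors of norm at most $2$, with this property:

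> **(N)** If, at a time in $I'$, such a system of inequalities is satisfied by $\zeta(y)$ for a set of $y\in R$ of volume at least $e^{-\Lambda}$, then it is satisfied by an element of $\mathcal N(f)$.

Put $J=\lfloor n/\Lambda^{14}\rfloor$ and $P=\Lambda^2J$. Let $\mathcal F(f)$ consist of $\mathcal N(f)$ and of all vectors $J^{-1/2}(\zeta_1+\dots+\zeta_J)$ of norm at most $3$ with $\zeta_i\in\mathcal N(f)$. Then $\#\mathcal F(f)\le e^{3P/\Lambda}$. The *children* of $f$ are
$$f^\theta=\min(f\circ g_{\sqrt n\theta},\ f\circ g_{-\sqrt n\theta}),\qquad\theta\in\mathcal F(f).$$
By log-concavity $f^\theta\le f$, and $f^\theta$ is admissible. By Lemma 2,
$$\int(f-f^\theta)\le\sqrt n\int|\partial_\theta f|\le P/4.$$

Starting from $f^\circ$, we get a rooted tree whose nodes are labelled by admissible functions. The tree does not depend on $L$. Give each node $f$ of generation $i$ the weight $\pi_f=e^{-iP}$. Then
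$$\sum_f\pi_f\le2,\qquad\int f\ge V-Cn-iP/4.\tag{7}$$

For a node $f$, a time $t$ and a grid $\Gamma$, put
$$\Phi=\Phi_t^f(\Gamma)=\prod_{y\in\Gamma}\phi(y),\qquad F=\sum_{y\in\Gamma}f_t(y),\qquad G=\sum_{y\in\Gamma}\xi(y),\qquad\mathcal Q=\sum_{y\in\Gamma}|\xi(y)|^2.$$
The sums converge by (4). Call $(f,\Gamma)$ *stable* at time $t$ if $\Phi_t^{f^\theta}(\Gamma)\le e^{4P}\Phi_t^f(\Gamma)$ for every child $f^\theta$.

**Proposition 7.** *Fix a node $f$ and $t\in I$. Outside a negligible event, if $L$ is good, $F\le H$ and $(f,\Gamma)$ is stable, then:*

1. $|G|^2\le\lambda^{10}n$;
2. $\sum_{y\in\Gamma}f_t(y)\sum_\theta|\theta z|^2\le n\lambda^{-12}$, *where $\theta$ runs over an orthonormal basis of $\mathcal A^\perp$;*
3. $|G|^2\le2\mathcal Q+n\lambda^{-9}$;
4. $|G|^2\le\mathcal Q+n\lambda^{-9}$ *if $\Gamma$ is not symmetric.*

*Proof.* **Step 1: reductions.** Let $A_0=\{y\in\Gamma:f_t(y)\ge e^{-\lambda}\}$. Then $A_0\subset R$ and $\#A_0\le He^\lambda$. By (4) and (G2),
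$$\sum_{\Gamma\setminus A_0}f_t\le e^{-\lambda/4}\sum_\Gamma f_t^{3/4}\le e^{-\lambda/5}.$$
So the points outside $A_0$ affect the assertions by $o(1)$. Assertion 2 follows from Lemma 5 with weights $f_t$ and the codimension bound of Lemma 2.

Write $w(A)=\sum_Aw$ and $G_A=\sum_A\xi$. We have $w\le\lambda/2$ and $w(A_0)\le\lambda n/2$. Lemma 5 and Cauchy–Schwarz give
$$\sum_{y\in A}|\langle\xi(y),\theta\rangle|\le\lambda^4\sqrt{w(A)}\,|\theta|\qquad(A\subset A_0,\ \theta\in\mathcal A).\tag{8}$$
In particular $|G_A|\le\lambda^4\sqrt{w(A)}$, which proves assertion 1.

The flow commutes with shears, and $f_t$ is log-concave on cosets of $E$. Hence
$$(f^\theta)_t\le\min_\pm f_t\circ g_{\pm\sqrt n\theta}\le f_t\exp(-\sqrt n\,|\partial_\theta\log f_t|).$$
Passing to the child therefore increases $\log\phi$ by at least $\frac12\min(f_t,\sqrt n|\partial_\theta f_t|)$. By stability,
$$\sum_{y\in A_0}\min\big(w(y),\sqrt n\,|\langle\xi(y),\theta\rangle|\big)\le\lambda P\qquad(\theta\in\mathcal F(f)).\tag{9}$$
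In fact the sum is at most $8P\log^4n$.

Now keep $A_0$ fixed, and replace $t$ by the nearest time in $I'$ in the definitions of $w,\xi,\zeta$. This changes $|G_{A_0}|^2$, $\sum_{A_0}|\xi|^2$, $w(A_0)$ and the sum in (9) by $o(1)$. So (8) and (9) remain true. We claim that, for every simple $A\subset A_0$,
$$\Big|\sum_{y\ne y'\in A}\langle\xi(y),\xi(y')\rangle\Big|\le n\lambda^{-10}.\tag{10}$$

Given (10), assertion 3 follows by splitting $A_0$ into two simple sets. For assertion 4, let $A'$ be the set of points of $A_0$ in antipodal pairs. By Lemma 6(a) and (8), $|G_{A'}|\le\lambda^{-15}\sqrt n$ and $|G_{A_0\setminus A'}|\le\lambda^5\sqrt n$. Now apply (10) to $A_0\setminus A'$. It remains to prove (10).

**Step 2: a typical point of $R$ interacts weakly with $A$.** We show that, for all $y'\in R$ outside a set of volume $6e^{-\Lambda}$, the vector $\zeta'=\zeta(y')$ satisfies:

* (i) $|\langle\zeta',\zeta(y)\rangle|\le\Lambda/\sqrt n$ for all $y\in A$;
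* (ii) $\sum_{y\in A}w(y)\langle\zeta',\zeta(y)\rangle^2\le\Lambda^{-9}$;
* (iii) $|\langle\zeta',G_A\rangle|\le1/\Lambda$.

By (5),
$$\operatorname{vol}\{y'\in R:|\langle\zeta(y'),\theta\rangle|>\Lambda/\sqrt n\}\le e^{-3\Lambda}\qquad(\theta\in\mathcal A,\ |\theta|\le2).\tag{11}$$
So (i) fails on volume at most $e^{-2\Lambda}$.

If $\zeta'\in\mathcal N(f)$ satisfies (i), then (9) bounds the sum in (ii) by $\Lambda^2\lambda P/n\le\Lambda^{-9}$. By (N), the set where (i) holds and (ii) fails has volume less than $e^{-\Lambda}$.

Suppose that, for one choice of sign, (i) and $\pm\langle\zeta',G_A\rangle>1/\Lambda$ hold on volume at least $2e^{-\Lambda}$. Let $\mathcal N'$ be the set of elements of $\mathcal N(f)$ with these two properties. It is nonempty by (N).

Let $\nu$ be the point of least norm in the convex hull of $\mathcal N'$. If $\nu\ne0$, every element of $\mathcal N'$ has inner product at least $|\nu|$ with $\nu/|\nu|$. By (11) and (N), some element has inner product at most $\Lambda/\sqrt n$. Hence $|\nu|\le\Lambda/\sqrt n$.

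Draw $\zeta_1,\dots,\zeta_J$ independently from a distribution on $\mathcal N'$ with mean $\nu$, and put $\theta=J^{-1/2}\sum\zeta_i$. Then $\mathbb E|\theta|^2\le5$. By (i) and Hoeffding's inequality, with probability $1-o(1)$,
$$\sqrt n\,|\langle\zeta(y),\theta-\sqrt J\nu\rangle|\le\Lambda^2\quad\text{for all }y\in A .$$
Fix such a $\theta$ with $|\theta|\le3$, so that $\theta\in\mathcal F(f)$.

By (9), the points with $\sqrt n|\langle\zeta(y),\theta\rangle|>1$ have total weight at most $\lambda P$. For these points use the last display and (8), applied to $\nu$. For the other points use (9). This gives
$$\frac{\sqrt{nJ}}\Lambda\le\sqrt n\,|\langle G_A,\theta\rangle|\le\Lambda^2\lambda P+\lambda^4\sqrt{\lambda P}\sqrt{nJ}\,|\nu|+\lambda P\le\Lambda^5J .$$
But the left side is at least $\Lambda^6J$. This contradiction completes Step 2.

**Step 3: sampling.** Form $S\subset A$ by including each $y$ independently with probability $p_y=\lambda^{-5}w(y)\le\frac12$. Put $\theta_S=\sum_{y\in S}\zeta(y)$. By independence,
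$$\lambda^{-5}\sum_{y\ne y'\in A}\langle\xi(y),\xi(y')\rangle=\mathbb E_S\sum_{y\in A\setminus S}\frac{\langle\xi(y),\theta_S\rangle}{1-p_y}.\tag{12}$$
Also $\mathbb E_S\#S\le n\lambda^{-4}$, and $\mathbb E_S|\theta_S|^2\le4n\lambda^{-4}+\lambda^{-10}|G_A|^2\le n$.

If $\zeta'$ satisfies (i)–(iii), Bernstein's inequality gives $\mathbb P_S(|\langle\zeta',\theta_S\rangle|>2/\Lambda)\le e^{-2\Lambda}$. By Step 2, Markov's inequality and Chernoff's bound, with probability at least $1-e^{-\Lambda/3}$ we have
$$\#S\le k/2,\qquad\operatorname{vol}\{y'\in R:|\langle\zeta(y'),\theta_S\rangle|>2/\Lambda\}\le e^{-\Lambda/2}.$$
The other samples contribute $o(1)$ to (12), since $\#A\le e^{2\lambda}$.

Take such an $S$ and a maximal free subset $S'\subset S$. By Lemma 3, $|\theta_S-\theta_{S'}|\le2\ell$. By (11), the set
$$Y(S')=\{y'\in R:|\langle\zeta(y'),\theta_{S'}\rangle|>3/\Lambda\}$$
has volume at most $e^{-\Lambda/3}$.

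The assignment $S'\mapsto Y(S')$ depends on $f$ and $t$, but not on the grid. So Lemma 4 applies, and $Y(S')$ contains at most $7H/\Lambda$ points of $A\setminus S$. By (8),
$$\sum_{y\in A\setminus S}|\langle\xi(y),\theta_S\rangle|\le\frac{3\lambda n}\Lambda+\lambda^4\sqrt{\frac{7\lambda H}\Lambda}\,\big(|\theta_S|+2\ell\big)+2\ell\lambda^4\sqrt{\lambda n}.$$
The right side has expectation $o(n\lambda^{-15})$. With (12), this proves (10). ∎

## 6. The end of the flow

Integrals over tori are taken with respect to Haar probability measure.

**Proposition 8.** *With probability $1-o(1)$,*
$$\sum_f\pi_f\int_{\mathbb R^n/L}\Phi_T^f(x+L)\,dx\le e^{-V+Cn}.$$

*Proof.* **The function $f_T$ is mostly small.** Write $K_\rho=K+\rho B$. Gaussian smoothing decreases $L^2$ norms on each coset of $E$. With Jensen's inequality, this gives
$$\int_{|z|\ge1/2}f_T^2\le\int_0^\infty\alpha e^{-\alpha\rho}\,\mathbb E\operatorname{vol}\big(K_\rho\cap(K_\rho+\sqrt{T/2}\,\gamma)\big)\,d\rho\le e^{-c\log^{5/2}n}.$$
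For $\rho\le1$ we used (3), and (1) for $K_\rho$, whose associated norm is at least $\|\cdot\|/e$. For $\rho>1$ we used $\operatorname{vol}K_\rho\le Ve^\rho$. By (T5), $\int_{|z|<1/2}f_T=o(n)$. So the integral of $f_T$ over $\{f_T>e^{-\log^2n}\}$ is $o(n)$.

**A minorant that tolerates small translations.** Let $M=(K-K)\cap\{|z|\le4\}$ and $M_0=n^{-3}M$. Since $M$ contains a translate of $K^-\cap\{|z|\le2\}$, its volume is at least $1$.

Put $f^-(y)=\inf_{v\in M_0}f(y+v)$. Applying (2) to the level sets $\{f\ge e^{-\alpha\rho}\}\subset K_\rho$ gives $\int f^-\ge\int f-CV/n$. Define
$$h(y)=\beta^2\,1\{f_T(y)\le e^{-\log^2n}\}\ \mathbb E\big[1\{\sqrt T|\vartheta|\le n\}\,f^-(g_{\sqrt T\vartheta}\,y)\big].$$
If $v\in M_0$ and $|\theta|\le n$, then $g_\theta v-v$ lies in $E$ and has length at most $4n^{-2}$. Also $\mathbb P(\sqrt T|\vartheta|>n)\le Td/n$. Therefore
$$h\le e^{-\log^2n},\qquad\int h\ge\int f-Cn,\qquad h(y)\le\beta f_T(y+v)\quad(v\in M_0).\tag{13}$$

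**Squaring.** Choose a prime $p\in[n^4,2n^4]$ and an integer $r$ with $50\log n\le2^r<100\log n$. Let $L_0$ be Haar-random of covolume $p^r$, and let $u_1,\dots,u_r$ be independent and uniform modulo $L_0$.

By (T3), with probability $1-o(1)$ the lattice $p^{-1}L_0$ has a fundamental domain inside $M_0/r$. Use it to round each $u_j$ to $v_j\in p^{-1}L_0/L_0$. The $v_j$ are independent and uniform, so they are linearly independent over $\mathbb F_p$ with probability $1-o(1)$. By (T4), the law of $L=L_0+\sum\mathbb Zv_j$ is within $o(1)$ of $\mu_n$ in total variation.

Put $h_0=(p/2)^rh\le n^{-2}$ and
$$\chi(x)=\exp\Big(-\sum_{y\in x+L_0}h_0(y)\Big),\qquad\mathcal I_j=\int_{\mathbb R^n/L_0}\prod_{\omega\in\{0,1\}^j}\chi\Big(x+\sum_{i\le j}\omega_iu_i\Big)dx .$$
Averaging over $u_{j+1}$ gives $\mathbb E_{u_{j+1}}\mathcal I_{j+1}=\mathcal I_j^2$. Since $2^{-r}\int h\le n/10$, the rescaled form of (T2) gives $\mathbb E\mathcal I_0\le C\exp(-2^{-r}\int h)$.

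Each coset of $L_0$ in $L$ has exactly $2^r$ representations as $b+\sum\omega_iv_i$, with $b\in L/L_0$ and $\omega\in\{0,1\}^r$. By (13),
$$\log\Phi_T^f(x+L)\le p^{-r}\sum_{b\in L/L_0}\sum_\omega\log\chi\Big(x+b+\sum_i\omega_iu_i\Big).$$
Jensen's inequality now gives $\int\Phi_T^f\,dx\le\mathcal I_r$.

For $f$ in generation $i$, put $s=n/\log n+4iP/\Lambda$. By Markov's inequality, outside probability $Cre^{-s}$ we have $\mathcal I_0\le\exp(s-2^{-r}\int h)$ and $\mathcal I_{j+1}\le e^s\mathcal I_j^2$ for all $j$. Then (7) and (13) give
$$\mathcal I_r\le\exp\Big(-\int h+200s\log n\Big)\le e^{-V+Cn+iP/2}.$$
Generation $i$ has at most $e^{3iP/\Lambda}$ nodes. So the failure probabilities sum to $o(1)$, and summing with the weights $e^{-iP}$ proves the proposition. ∎

## 7. Proof of the upper bound

Take $C_0=C_1+10$, and put
$$Z_*=(\log n)^{-4n}\operatorname{vol}D,\qquad\eta=(\log n)^{-2(C_1+5)n},\qquad\Psi(u)=\sqrt{u+\eta}-\sqrt\eta .$$
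Then $Z_*\ge e^{-2n\log n}$, and
$$\Psi(u)\le\min(\sqrt u,\,u/\sqrt\eta),\qquad0\le u\Psi'(u)\le\Psi(u),\qquad\Psi(au)\ge\sqrt a\,\Psi(u)\quad(a\ge1).$$
The concavity of $\Psi$ will absorb the factor $2$ in Proposition 7(3). Define
$$Z_t(L)=\sum_f\pi_f\int_{\mathbb R^n/L}\Psi\big(\Phi_t^f(x+L)\big)\,dx .$$
By Proposition 8 and the choice of $V$,
$$\mathbb P(Z_T>Z_*)=o(1).\tag{14}$$

### A hole makes $Z_{1/n}$ large

Suppose $L$ is good and $L+K\ne\mathbb R^n$. Then some grid $\Gamma=x+L$ misses $K$. Let $v$ be uniform in $D/\alpha$.

Suppose $y\notin K+jW$, where $j\ge0$, and put $s=j+\log^2n$. There is $u\ne0$ with $\langle y,u\rangle\ge h_{K^-}(u)+sh_W(u)$. So $\varphi(y+v)\le e^{-s}$ unless $|\langle v,u\rangle|\ge sh_{\mathcal E}(u)$. By Borell's lemma, the latter has probability at most $Ce^{-cs}$. By (G2),
$$\mathbb E_v\sum_{y\in\Gamma}\varphi(y+v)\le C\sum_{j\ge1}(nj)^Ce^{3j/\alpha}e^{-c(j+\log^2n)}=o(1).$$

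Admissibility gives $f^\circ_{1/n}\le2\varphi$. Hence $\Phi_{1/n}^{f^\circ}(\Gamma+v)\ge\frac12$ for at least half of the $v$. By (G1), $D/\alpha$ embeds in the torus. Therefore
$$Z_{1/n}(L)\ge\tfrac14\alpha^{-n}\operatorname{vol}D\ge e^nZ_* .\tag{15}$$

### Interpolation

Let $\psi$ be smooth and nondecreasing, equal to $0$ below $\log Z_*$ and to $1$ above $\log Z_*+n$, with $\psi'\le C/n$ and $|\psi''|\le C/n^2$. We show that
$$-\frac d{dt}\mathbb E\psi(\log Z_t)\le C\lambda^{-9}\qquad(t\in I).\tag{16}$$
Since $T\lambda^{-9}\to0$, (14) and (16) give $\mathbb P(Z_{1/n}\ge e^nZ_*)=o(1)$. With (15), this proves the theorem.

We first justify differentiation. Differentiating the density of $\sqrt t\vartheta$ and using admissibility shows that each derivative of $f_t$ of order at most three, in $t$ or along shears, is at most $C_nf_t$ in absolute value. Here $C_n$ depends only on $n$. Since $\Phi\le e^{-F/2}$, the corresponding derivatives of $\Psi(\Phi)$ are bounded uniformly in $f$, $t$ and $\Gamma$. So we may differentiate under all sums and integrals.

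Let $\nabla$ and $\mathcal L$ be the gradient and Laplacian for the action of the shears $g_\theta$, $\theta\in\mathcal A$, on grids and on lattices. They commute with integration over $x$, because shears preserve volume. The chain rule and the heat equation give $(\mathcal L-2\partial_t)\Psi(\Phi)=\Phi\Psi'(\Phi)\,\Xi$, where
$$\Xi=\Big(1-\frac\Phi{2(\Phi+\eta)}\Big)|G|^2-\mathcal Q+\sum_{y\in\Gamma}\sum_\theta\frac{\beta\,\partial_\theta^2f_t(y)}{\phi(y)} .$$
Here $\theta$ runs over an orthonormal basis of $\mathcal A^\perp$. By log-concavity, each term of the double sum is at most $\lambda^2f_t(y)|\theta z|^2$. In particular, $\Xi$ and $|G|^2$ are always at most $n(1+F)^2$.

Let $\langle\cdot\rangle$ denote expectation over $(f,x)$ with density $\pi_f\Psi(\Phi)/Z_t$. Invariance of $\mu_n$ gives $\mathbb E\mathcal L\psi(\log Z_t)=0$. Hence
$$-2\frac d{dt}\mathbb E\psi(\log Z_t)=\mathbb E\Big[\psi'\,\frac{(\mathcal L-2\partial_t)Z_t}{Z_t}+(\psi''-\psi')|\nabla\log Z_t|^2\Big].$$
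Since $\psi'\ge0$ and $0\le\Phi\Psi'(\Phi)\le\Psi(\Phi)$, this is at most
$$C\,\mathbb E\Big[1\{Z_t\ge Z_*\}\Big\langle\frac{\max(\Xi,0)}n+\frac{|G|^2}{n^2}\Big\rangle\Big].\tag{17}$$

States with $F>H$ contribute $O(e^{-n})$ to (17), because $\Psi(\Phi)\le e^{-F/4}$. On all other states the integrand is at most $n^3$. The following four classes therefore contribute $O(n^{-7})$ in total.

* **$L$ is not good.** This has probability $O(n^{-10})$.
* **The grid lies in the negligible event of Proposition 7 for $(f,t)$.** The expected mass is $O(e^{-H/2}/Z_*)$.
* **$(f,\Gamma)$ is not stable.** Then some child has at least $e^P$ times the density of $f$ at the same $x$. Each node has at most one parent, so the mass is at most $e^{-P}$.
* **$\Gamma$ is symmetric and $\Phi\le n\eta$.** By Lemma 6(b), the mass is at most $2\sqrt n\,(\log n)^{-n}$.

Proposition 7 applies to every remaining state. It gives $|G|^2\le\lambda^{10}n$, and it bounds the double sum in $\Xi$ by $n\lambda^{-10}$. If $\Gamma$ is not symmetric, assertion 4 gives $\Xi\le2n\lambda^{-9}$. If $\Gamma$ is symmetric, then $\Phi>n\eta$, so the coefficient of $|G|^2$ is at most $\frac12+\frac1n$. Assertion 3 then gives the same bound.

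Thus (17) is $O(\lambda^{-9})$. This proves (16) and the theorem. ∎
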